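\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\voct}{v_{\mathrm{oct}}}

\title{Hyperbolic Knots with Long Meridians in 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed orientable 3-manifold. We prove that $M$ contains hyperbolic knots whose meridian lengths tend to 5. For $M=S^3$, this gives a negative answer to the question of whether meridian length is always at most 4. We then prove that the upper bound of 6 given by the 6-Theorem can be lowered by a definite amount when $M$ is reducible or Seifert fibered, and in particular for knots in $S^3$.
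\end{abstract}

\maketitle

\section{Introduction}

A knot $K$ in a closed, connected, orientable 3-manifold $M$ is hyperbolic if its complement carries a complete finite-volume metric of curvature $-1$. The boundary of the maximal cusp is then a Euclidean torus. The length of the geodesic on this torus that represents the meridian is the \textit{meridian length} $\ell(K)$.

In \cite{Myers}, Myers showed that every such $M$ contains a hyperbolic knot. Adams, Gomez-Paz, Kang, Krause, Li, Marple and Tan \cite{Handlebody} obtained handlebodies of every genus with hyperbolic complement. They point out that theorems of this kind attach hyperbolic invariants to manifolds that need not be hyperbolic. Among these invariants, meridian length is the one that governs the passage from the knot complement back to $M$. By the 6-Theorem of Agol \cite{Agol} and Lackenby \cite{Lackenby}, together with geometrization, $\ell(K)\le 6$ whenever $M$ is not hyperbolic.

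There has been a wide gap between this bound and the examples. For a knot in $S^3$ with $c$ crossings, $\ell(K)\le 6-7/c$ by \cite{ACFGK}. To our knowledge, the longest meridians previously found for knots in $S^3$ approach 4 from below \cite{Agol, Purcell}, and it has been asked whether $\ell(K)\le 4$ always holds; see the survey \cite{FKP}. For links, the survey records an example of Goerner \cite{Goerner} in which all meridians have length $\sqrt{21}\approx 4.58$. Our main theorem passes both values, in every 3-manifold.

\begin{theorem}\label{mainthm}
Every closed, connected, orientable 3-manifold contains a sequence of hyperbolic knots $K_N$ with $\ell(K_N)\to 5$.
\end{theorem}

The case of the 3-sphere gives the following.

\begin{cor}\label{spherecor}
For each $\epsilon>0$ there are infinitely many hyperbolic knots in $S^3$ with meridian length greater than $5-\epsilon$. They can be taken to have volume less than $48\voct$, where $\voct\approx 3.6639$ is the volume of the regular ideal octahedron.
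\end{cor}

In the other direction, the 6-Theorem is sharp for toroidal fillings \cite{Agol}. Hoffman and Purcell \cite{HP} observed that it appears to be sharp in no other case. They showed that a slope of length exactly 6 cannot give a small Seifert fibered space, and they related reducible fillings to horoball packings of planar surfaces. We prove a uniform gap.

\begin{theorem}\label{gapthm}
If $K$ is a hyperbolic knot in a closed orientable 3-manifold that is reducible or Seifert fibered, then $\ell(K)<6-\frac{1}{4000}$.
\end{theorem}

So the supremum of the meridian lengths of hyperbolic knots in $S^3$ is at least 5 and is strictly less than 6. We do not determine its exact value, and the constant in Theorem \ref{gapthm} has not been optimized.

The strategy for Theorem \ref{mainthm} is to glue two hyperbolic handlebody complements along their totally geodesic boundaries. By \cite{CFMP}, the complement of the 1-skeleton of a triangulation decomposes into regular ideal octahedra. The meridian of an edge then has length equal to its valence, and in the 600-cell every valence is 5. Gluing two such complements yields a manifold with many cusps. The difficulty is to arrange that all but one of them can be filled along arbitrarily long slopes without losing control of the topology. Removing auxiliary cusps by long fillings is also the method of \cite{Purcell}.

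Section \ref{prelim} contains the gluing lemma and the facts we need about open books. In Section \ref{calculations}, we glue two copies of a quotient of the 600-cell and list the cusps. In Section \ref{mainproof}, we recognize the result as a link complement in the product of a one-holed torus with a circle, and we pass to a finite cover to prove Theorem \ref{mainthm}. Section \ref{bounds} proves Theorem \ref{gapthm} and is independent of the others.

\section{Preliminaries}\label{prelim}

We use the hyperbolic Dehn surgery theorem in the following standard form. See \cite[Chapters 5 and 6]{Thurston} and \cite[Chapter E]{BP}.

\begin{theorem}[Thurston]\label{dehn}
Let $Z$ be an orientable finite-volume hyperbolic 3-manifold with at least two cusps, and let $C$ be one of them. Let $Z_N$ be a sequence of Dehn fillings of all the other cusps, in which no slope is used infinitely often. Then $Z_N$ is hyperbolic for large $N$, and $Z_N$ converges geometrically to $Z$. The length of each slope on the maximal cusp at $C$ converges to its length in $Z$. The volume of $Z_N$ is less than that of $Z$ and converges to it.
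\end{theorem}

Let $\cT$ be a triangulation of a closed oriented 3-manifold. We allow identifications among the faces of a single tetrahedron. The \textit{valence} of an edge is the number of tetrahedra around it, counted with multiplicity. Let $X$ be the exterior of the 1-skeleton. Its boundary consists of an annulus for each edge and a holed sphere for each vertex. The holes correspond to the vertices of the vertex link, that is, to the ends of edges.

\begin{definition}
Let $\cT'$ be a second copy of $\cT$, with exterior $X'$. A \textit{pairing} is a bijection from the vertices of $\cT$ to the vertices of $\cT'$, together with an orientation-preserving simplicial isomorphism between the links of each two corresponding vertices.

A pairing matches the ends of edges of $\cT$ with those of $\cT'$. It therefore strings the edges into \textit{circuits} that alternate between the two copies. Let $Z$ be the orientable manifold obtained by gluing $X$ to $X'$ along the holed spheres. It has one boundary torus for each circuit. The \textit{meridian} of a circuit is the core of any of its annuli.
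\end{definition}

The hyperbolic structure on $X$ in the next lemma is due to Costantino, Frigerio, Martelli and Petronio \cite{CFMP}.

\begin{lemma}[Gluing Lemma]\label{gluing}
If $\cT$ has $k$ tetrahedra, then the interior of $Z$ is hyperbolic with volume $2k\voct$. It has cusp neighborhoods with disjoint embedded interiors, on which the meridian of a circuit has length equal to the valence of its edges. If two edges of a circuit are sides of a common triangle, then the neighborhood of that cusp is maximal.
\end{lemma}

\begin{proof}
Truncate the vertices of a tetrahedron and shrink its six edges to ideal points. The result is an octahedron, with four faces coming from faces of the tetrahedron and four from its vertices. Faces of the two kinds alternate around each ideal vertex. Make it a regular ideal octahedron, so that all dihedral angles are $\pi/2$.

Gluing faces of the first kind gives $X$, with its annuli removed, a hyperbolic structure with totally geodesic boundary. Each boundary component is a vertex link built from ideal triangles. The pairing sends ideal triangles to ideal triangles, so in $Z$ four right angles meet along every edge.

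The regular ideal octahedron has a symmetric family of six horoballs that are tangent along its twelve edges. Each horoball meets only the faces that contain its center, and its boundary meets the octahedron in a unit square. An isometry between two faces preserves the points of tangency. So the pieces fit together into cusp neighborhoods with disjoint embedded interiors, and the structure is complete. The annulus of an edge of valence $d$ is a ring of $d$ unit squares, so its core has length $d$. Two sides of a triangle correspond to tangent horoballs, which gives the last statement.
\end{proof}

Write $T_c$ for the Dehn twist about a curve $c$. If $c$ lies in a fiber of a surface bundle, then for each integer $k$ there is a Dehn surgery on $c$ that inserts $T_c^k$ into the monodromy at that fiber \cite{Lickorish}. We call it the \textit{$k$-surgery} on $c$. Different values of $k$ give different slopes.

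Let $\Sigma_m$ be the torus with $m$ holes. The next two lemmas are well known.

\begin{lemma}\label{openbook}
Every closed, connected, orientable 3-manifold has an open book decomposition with page $\Sigma_m$ for all sufficiently large $m$.
\end{lemma}

\begin{proof}
There is an open book with planar pages \cite[Section 10K]{Rolfsen}. Plumbing a Hopf band along a boundary-parallel arc adds a hole to the page. Plumbing one along an arc between two different holes raises the genus to one.
\end{proof}

\begin{lemma}\label{generators}
Let $\beta_1,\dots,\beta_m$ be disjoint nonseparating curves that cut $\Sigma_m$ into pairs of pants, each containing one component of $\partial\Sigma_m$. Let $\alpha$ be a simple closed curve meeting each $\beta_i$ once. The twists about $\alpha$, the $\beta_i$ and the boundary components generate the mapping class group of $\Sigma_m$ relative to its boundary.
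\end{lemma}

\begin{proof}
We may replace the holes by punctures and work in the pure mapping class group. For $m=1$ this group is $\mathrm{SL}_2(\Z)$, and the claim is standard. For $m>1$, let $p$ be the puncture between $\beta_{m-1}$ and $\beta_m$. By induction and the Birman exact sequence \cite[Chapter 4]{FM}, it suffices to show that the subgroup $G$ generated by our twists contains all pushes of $p$.

Let $x$ and $y$ be the loops through $p$ parallel to $\beta_m$ and $\alpha$. The push along $x$ is $(T_{\beta_{m-1}}T_{\beta_m}^{-1})^{\pm1}$, so it lies in $G$. Conjugating by $T_\alpha$ shows that the push along $y$ lies in $G$. Conjugating that by $T_{\beta_i}$ gives the push along the loop $x_i$ obtained by joining $\beta_i$ to $p$ along $y$. The loops $y,x_1,\dots,x_{m-1}$ generate the fundamental group of the torus with the other $m-1$ punctures.
\end{proof}

\section{Calculations in the 600-Cell}\label{calculations}

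The 600-cell is the regular triangulation of $S^3$ in which every vertex link is an icosahedron \cite{Coxeter}. Put $\zeta=e^{\pi i/10}$, and define $R>r>0$ by $R^2=(5+\sqrt5)/10$ and $r^2=1-R^2$. For $j,k\in\Z/10$, the 120 vertices in $\mathbb{C}^2$ are
\[
a_j=(\zeta^{2j},0),\qquad b_k=(0,\zeta^{2k}),\qquad
w_{jk}=\begin{cases}(R\zeta^{2j+1},\,r\zeta^{2k+1})& j+k\text{ even},\\ (r\zeta^{2j+1},\,R\zeta^{2k+1})& j+k\text{ odd}.\end{cases}
\]
Two vertices are adjacent when their real inner product is $\cos(\pi/5)$. The $a_j$ form a decagon $A$, the $b_k$ form a decagon $B$, and $A\cup B$ is a Hopf link.

When $j+k$ is even, we label the twelve edges leaving $w_{jk}$ as follows. The edge $t$ goes to $a_{j+1}$ and the edge $u_0$ goes to $a_j$. The other ten go to the vertices $w$ whose indices differ from $(j,k)$ by these amounts:
\[
\begin{array}{c|c|c|c|c}
u_1&u_2&u_3&u_4&s\\ \hline
(0,2)&(1,1)&(1,-1)&(0,-2)&(-1,0)\\[6pt]
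v_0&v_1&v_2&v_3&v_4\\ \hline
(1,0)&(0,-1)&(-1,-1)&(-1,1)&(0,1)
\end{array}
\]
When $j+k$ is odd, $t$ goes to $b_{k+1}$, $u_0$ goes to $b_k$, and the two entries of each vector are interchanged.

In both cases, the link is the icosahedron in which $t$ is adjacent to every $u_i$, $s$ is adjacent to every $v_i$, the $u_i$ and the $v_i$ form pentagons in cyclic order, and $v_i$ is adjacent to $u_{i\pm2}$. We use two of its rotations:
\begin{align*}
\rho&=(u_0\,u_1\,u_2\,u_3\,u_4)(v_0\,v_1\,v_2\,v_3\,v_4),\\
h&=(t\,u_1)(u_0\,u_2)(u_3\,v_3)(u_4\,v_4)(v_0\,v_2)(v_1\,s).
\end{align*}
The second is the half-turn about the midpoint of the edge $tu_1$.

\begin{construction}\label{con:pairing}
Multiplication of the two coordinates by fifth roots of unity reduces the indices $j,k$ modulo 2. This group of order 25 acts freely off $A\cup B$. The quotient is again $S^3$, and the images of $A$ and $B$, which we call by the same names, form a Hopf link.

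Let $\cT$ be the quotient triangulation. It has 24 tetrahedra and 32 edges. Four edges lie in $A\cup B$, and the other 28 have valence 5. The vertices are $a_0,a_1,b_0,b_1$ and
\[
x_0=w_{00},\qquad x_1=w_{10},\qquad x_2=w_{11},\qquad x_3=w_{01}.
\]
The links of the $x_i$ are icosahedra. Multiplication of both coordinates by $\zeta^2$ induces a symmetry $\tau$ of $\cT$. It interchanges $a_0$ with $a_1$ and $x_0$ with $x_2$, and it preserves the labels.

In the second copy $\cT'$, let $x_i'$ denote the copy of $x_{2-i}$, with indices modulo 4. Define a pairing as follows.
\begin{enumerate}
\item At $a_0$ and $a_1$, use $\tau$. At $b_0$ and $b_1$, use the identity.
\item Pair $x_i$ with $x_i'$, sending the end labeled $d$ to the end labeled $g_i(d)$, where
\begin{gather*}
g_0=\rho,\qquad g_1=\rho^{-1},\qquad g_3=h,\\
g_2=\rho\circ h=(t\,u_2\,u_1)(u_0\,u_3\,v_4)(u_4\,v_0\,v_3)(s\,v_2\,v_1).
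\end{gather*}
\end{enumerate}
From now on, $Z$ is the manifold determined by this pairing.
\end{construction}

Write $d^i$ for the end labeled $d$ at $x_i$ or $x_i'$, and write $*$ for an end on $A\cup B$. By the table of labels, the edges of $\cT$ outside $A\cup B$ are
\[
t^i{*},\qquad u_0^i{*},\qquad u_1^iu_4^i,\qquad u_2^iv_2^{i+2},\qquad u_3^iv_3^{i+2},\qquad v_0^iv_1^{i+1},\qquad s^iv_4^{i+1}.
\]
The edges of $\cT'$ are the same, except that the last two families become $v_0^iv_1^{i-1}$ and $s^iv_4^{i-1}$. At $A\cup B$, the pairing joins each edge $t^i{*}$ or $u_0^i{*}$ to the edge of $\cT'$ with the same name.

\begin{claim}\label{circuits}
The pairing has ten circuits. Nine consist of one edge from each copy. These are the four circuits in $A\cup B$ and the following five:
\[
\begin{array}{c|ccccc}
&e_0&e_1&e_2&e_3&e\\ \hline
\text{in }\cT& t^0{*}& t^1{*}& v_0^1v_1^2& v_4^0s^3& v_0^0v_1^1\\
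\text{in }\cT'& t^0{*}& t^1{*}& v_4^1s^2& v_0^0v_1^3& v_1^0v_0^1
\end{array}
\]
The tenth circuit, which we call $K$, contains all 23 remaining edges of each copy.
\end{claim}

\begin{proof}
The nine short circuits are read off from Construction \ref{con:pairing}. The circuit $K$ is listed below. In each numbered row, we traverse an edge of $\cT$ and then an edge of $\cT'$. The appropriate $g_i$ sends the end of the first edge to the start of the second, and its inverse sends the end of the second edge to the start of the next row. Row 23 is followed by row 1.
\[
\begin{array}{r|l|l||r|l|l}
&\cT&\cT'&&\cT&\cT'\\ \hline
1& v_4^3\to s^2& v_2^2\to u_2^0& 13& u_1^1\to u_4^1& u_3^1\to v_3^3\\
2& u_1^0\to u_4^0& u_0^0\to *& 14& u_3^3\to v_3^1& v_2^1\to u_2^3\\
3& *\to u_0^0& u_1^0\to u_4^0& 15& u_0^3\to *& *\to u_0^3\\
4& u_3^0\to v_3^2& u_4^2\to u_1^2& 16& u_2^3\to v_2^1& v_1^1\to v_0^2\\
5& u_2^2\to v_2^0& v_3^0\to u_3^2& 17& u_4^2\to u_1^2& t^2\to *\\
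6& u_0^2\to *& *\to u_0^2& 18& *\to t^2& u_2^2\to v_2^0\\
7& v_4^2\to s^1& s^1\to v_4^0& 19& v_1^0\to v_0^3& v_2^3\to u_2^1\\
8& v_3^0\to u_3^2& v_4^2\to s^3& 20& u_3^1\to v_3^3& u_3^3\to v_3^1\\
9& v_1^3\to v_0^2& v_3^2\to u_3^0& 21& v_4^1\to s^0& s^0\to v_4^3\\
10& u_2^0\to v_2^2& v_1^2\to v_0^3& 22& u_4^3\to u_1^3& t^3\to *\\
11& v_2^3\to u_2^1& u_1^1\to u_4^1& 23& *\to t^3& u_1^3\to u_4^3\\
12& u_0^1\to *& *\to u_0^1& &&
\end{array}
\]
Each remaining edge appears exactly once.
\end{proof}

In each copy, let $H$ be the graph $A\cup B\cup e_0\cup e_1\cup e_2\cup e_3$. It contains every vertex. One component is $A$ with the arc $e_0\cup e_3$ attached at one end, and the other is $B$ with the arc $e_1\cup e_2$ attached at one end.

\begin{claim}\label{vertical}
In each copy, the exterior $E$ of $H$ is a product $T^2\times I$ in which $e$ is a vertical arc.
\end{claim}

\begin{proof}
The graph $H\cup e$ collapses to the union of $A\cup B$ with the path $e_0\cup e\cup e_1$. The complement of $A\cup B$ is foliated by the level tori of $|z_2|/|z_1|$. So it suffices to check that this ratio is strictly monotone along the path.

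Lift each of the three edges to a chord in $\mathbb{C}^2$, directed from $A$ toward $B$. A segment in $\mathbb{C}$ from modulus $p$ to modulus $q<p$, subtending an angle $\theta$, has decreasing modulus provided $q\le p\cos\theta$. Since $R<\cos(\pi/10)$ and $r<R\cos(\pi/5)$, the modulus $|z_1|$ decreases and $|z_2|$ increases along all three chords.
\end{proof}

\begin{claim}\label{crossings}
The circuit $K$ passes from one copy to the other exactly twice at the vertex $a_0$ of $\cT$, both times in the same direction. It does so exactly 23 times at the vertices of the component of $H$ that contains $A$.
\end{claim}

\begin{proof}
The edges at $a_0$ outside $A$ are $u_0^0{*}$ and $t^2{*}$. By rows 3 and 18, both are traversed away from $a_0$. The component in question has vertices $a_0,a_1,x_0,x_3$. These carry $2,1,9,11$ ends of edges of $K$, respectively.
\end{proof}

\section{Proof of Main Theorem}\label{mainproof}

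Let $S=\Sigma_1$ be the one-holed torus. We first identify $Z$ as a link exterior in $S\times S^1$.

\begin{lemma}\label{baselink}
There is a link $K\cup L$ in the interior of $S\times S^1$, with exterior homeomorphic to $Z$, that has the following properties.
\begin{enumerate}
\item $K$ is a knot, and its meridian has length 5 on its maximal cusp.
\item $L$ consists of eight curves lying in two fibers. One fiber contains two parallel nonseparating curves $\alpha,\alpha'$, a boundary-parallel curve and a curve bounding a disk. The other contains two parallel nonseparating curves $\beta,\beta'$, a boundary-parallel curve and a curve bounding a disk.
\item The classes of $\alpha$, $\beta$ and $\{\mathrm{pt}\}\times S^1$ form a basis of $H_1(S\times S^1)$. In this basis, the first and third coordinates of $[K]$ are nonzero.
\end{enumerate}
\end{lemma}

\begin{proof}
Fill the torus of the circuit $K$ along its meridian, and let $K$ also denote the core. Property (1) follows from Lemma \ref{gluing}. Indeed, the edges of $K$ have valence 5, and they account for eleven of the twelve ends at $x_2$, so two of them share a triangle.

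The filling restores the edges of $K$ to $X$ and $X'$. So the filled manifold is the union of the two copies of the exterior of $H\cup e$, glued along the holed spheres. By Claim \ref{vertical}, each copy is $S\times I$, where $\partial S\times I$ is the annulus of $e$.

By Claim \ref{circuits}, each edge of $H$ is matched at both ends with a single edge of the other copy of $H$. We can therefore extend the gluing over the eight annuli of $H$, using $\tau$ along $A$ and the identity along $B$. This produces an $S$-bundle over the circle. Leaving these annuli unglued amounts to removing their cores. So $Z$ is the exterior in this bundle of $K$ and the link $L$ formed by the eight cores.

Consider the two tori of $\partial E$. On the one around $A$, the gluing map agrees with $\tau$ outside a disk. On the one around $B$, it agrees with the identity outside a disk. Since $\tau$ is a translation of the level tori, the monodromy acts trivially on $H_1(S)$. For a one-holed torus, this implies that the bundle is $S\times S^1$.

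The two edges of $A$ give parallel curves $\alpha,\alpha'$, which are meridians of $A$. The two edges of $B$ give meridians $\beta,\beta'$ of $B$. Meridians of the Hopf link form a basis of $H_1(T^2)$. The curve of $e_0$ bounds a disk on its torus that contains the hole made by $e$, so it is boundary-parallel in $S$. The curve of $e_3$ bounds a disk that misses this hole. The curves of $e_1$ and $e_2$ behave in the same way on the other fiber. This proves (2) and the first part of (3).

By Claim \ref{crossings}, $K$ meets the fiber containing $\alpha$ an odd number of times. So the third coordinate of $[K]$ is nonzero. The sphere at $a_0$ gives an annulus between $\alpha$ and $\alpha'$ whose interior misses $L$. By the same claim, $K$ has algebraic intersection number $\pm2$ with this annulus. A twist along the annulus is a homeomorphism of the exterior of $L$. It carries $K$ to a knot in the class $[K]\pm2[\alpha]$ and preserves the meridian of $K$. Applying this twist if necessary, we make the first coordinate nonzero.
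\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{mainthm}]
Let $M$ be given, and let $\xi,\eta\colon H_1(S\times S^1)\to\Z$ be the first and third coordinates in Lemma \ref{baselink}. By Lemma \ref{openbook}, choose a prime $m>|\xi(K)|$ such that $M$ has an open book with page $\Sigma_m$. Let $\varphi$ be its monodromy.

The $m$-fold cyclic cover of $S$ determined by $\xi$ is $\Sigma_m$. In it, $\alpha$ has connected preimage, which we still call $\alpha$, and $\beta$ lifts to curves $\beta_1,\dots,\beta_m$ as in Lemma \ref{generators}. Let $\partial_1,\dots,\partial_m$ be the boundary components. For every sufficiently large $n$, allowing exponents to be zero, we can write
\[
\varphi=\prod_{j=1}^n\Big(T_\alpha^{p_j}\prod_{i=1}^m T_{\beta_i}^{q_{ij}}\Big)\prod_{i=1}^m T_{\partial_i}^{c_i}.
\]
Choose $n$ to be a prime larger than both $m$ and $|\eta(K)|$.

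Now take the cover $\Sigma_m\times S^1\to S\times S^1$ determined by $(\xi,\eta)$, with deck group $\Z/m\times\Z/n$. The class of $K$ generates this group. So the preimage $\widetilde K$ of $K$ is a knot, and its meridian maps homeomorphically to that of $K$. Let $\widetilde L$ be the preimage of $L$. The exterior $\widetilde Z$ of $\widetilde K\cup\widetilde L$ covers $Z$. Hence it is hyperbolic, and the meridian of $\widetilde K$ has length 5 on its maximal cusp.

The link $\widetilde L$ lies in $2n$ fibers, which alternate between two types. A fiber of the first type contains a parallel pair $\alpha,\alpha'$. A fiber of the second type contains parallel pairs $\beta_i,\beta_i'$ for $1\le i\le m$. Each of the $2n$ fibers also contains one curve parallel to each $\partial_i$, and $m$ curves that bound disks. Given a positive integer $N$, perform the following surgeries.
\begin{enumerate}
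\item In the $j$th fiber of the first type, do $(p_j+N)$-surgery on $\alpha$ and $(-N)$-surgery on $\alpha'$.
\item In the $j$th fiber of the second type, do $(q_{ij}+N)$-surgery on $\beta_i$ and $(-N)$-surgery on $\beta_i'$.
\item Do $N$-surgery on every other component of $\widetilde L$.
\end{enumerate}
The multiples of $N$ cancel within each parallel pair, and twists about curves that bound disks are trivial. So the result is the mapping torus of
\[
\varphi\prod_{i=1}^m T_{\partial_i}^{\,2nN-c_i}.
\]
Boundary twists do not change the homeomorphism type of a mapping torus, so this is the exterior of the binding in $M$. Under this identification, the meridian of the $i$th binding component is the slope
\[
[\{\mathrm{pt}\}\times S^1]\pm(2nN-c_i)[\partial_i].
\]
Filling these slopes gives $M$, and $\widetilde K$ becomes a knot $K_N\subset M$ with the same meridian.

Thus the exterior of $K_N$ is obtained from the fixed hyperbolic manifold $\widetilde Z$ by filling every cusp except that of $\widetilde K$. On each filled cusp, different values of $N$ give different slopes. By Theorem \ref{dehn}, $K_N$ is hyperbolic for large $N$, and $\ell(K_N)\to5$.
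\end{proof}

\begin{proof}[Proof of Corollary \ref{spherecor}]
The trefoil gives an open book for $S^3$ with page $S$ and monodromy $T_\alpha T_\beta$. So the preceding proof works with $m=n=1$ and $\widetilde Z=Z$. By Lemma \ref{gluing}, $Z$ has volume $48\voct$. The volumes of the $K_N$ approach this number from below, so infinitely many of these knots are distinct.
\end{proof}

\section{Length bounds}\label{bounds}

In this section, we prove Theorem \ref{gapthm}. We first reduce it to a statement about planar surfaces. The reduction follows Agol's proof of the 6-Theorem \cite{Agol}; see also \cite{HP}. We include it because we also need the case of annuli.

\begin{lemma}\label{planar}
Let $K$ be a hyperbolic knot in a closed orientable manifold $M$ that is reducible or Seifert fibered. Then there is a complete finite-area hyperbolic punctured sphere with a horocusp at each puncture, such that the horocusps have disjoint embedded interiors and all but at most two have boundary length $\ell(K)$.
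\end{lemma}

\begin{proof}
Let $V$ be a tubular neighborhood of $K$, and let $W$ be its exterior. We consider maps $\phi\colon\Delta\to M$ of three types.
\begin{enumerate}
\item[(D)] $\Delta$ is a disk whose boundary maps to a nontrivial loop in $V$.
\item[(S)] $\Delta$ is a sphere and $\phi$ is nontrivial in $\pi_2(M)$.
\item[(A)] $\Delta$ is an annulus whose boundary maps to nontrivial loops in $V$, and a spanning arc is not homotopic into $V$ relative to its endpoints.
\end{enumerate}
If $K$ has finite order in $\pi_1(M)$, we use type (D). Otherwise, if $\pi_2(M)\neq0$, we use type (S). In the remaining case, $M$ is an aspherical Seifert fibered space, so $\pi_1(M)$ has an infinite cyclic normal subgroup $J$. Put $C=\langle K\rangle$. Since $K^2$ commutes with $J$, either $J\subset C$ or some $g\notin C$ commutes with $K^2$. Also $C\ne\pi_1(M)$. In both cases there is $g\notin C$ with $gCg^{-1}\cap C\neq1$, and this gives a map of type (A).

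After a homotopy, $\phi$ sends a collar of $\partial\Delta$ and finitely many disjoint disks into $V$, and it sends the remaining planar surface $P$ into $W$. Call these disks \textit{islands}. Among all such maps of the chosen type, minimize the number of islands. Then the boundary of each island maps to a nonzero multiple of the meridian.

We claim that no essential embedded arc in $P$ is homotopic into $\partial W$. Given such an arc, homotope a band around it into $\partial W$. If the arc joins an island to a different island or to a collar, the number of islands drops. It cannot join two different collars, by the definition of type (A). So both ends lie on one island or collar, and adding the band creates two new boundary circles that map to $V$.

Suppose one of these circles bounds a disk $\Delta'\subset\Delta$ on the side away from the band. Then $\Delta'$ contains an island, but not all of them. If $\partial\Delta'$ is nontrivial in $V$, we are in type (D), and $\Delta'$ contradicts minimality. Otherwise, replace $\Delta'$ by a disk in $V$. In types (D) and (A), this contradicts minimality. In type (S), it splits the sphere into two spheres with fewer islands, one of which is nontrivial. If neither circle bounds such a disk, then we are in type (A) and both circles are parallel to the core. They cut off two annuli with fewer islands, one of which has type (A). This proves the claim.

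Since $W$ is hyperbolic, it is aspherical, its boundary is incompressible, and its peripheral subgroup is malnormal. Together with the claim, this gives $\chi(P)<0$.

Choose an ideal triangulation of the interior of $P$. By the claim, each edge is homotopic to a geodesic, so we can straighten each triangle. Horocyclic arcs around each puncture close up. We obtain a complete hyperbolic structure $F$ on the interior of $P$, and a 1-Lipschitz map from $F$ to $M\setminus K$.

Consider a puncture coming from an island. A small horocycle around it maps isometrically to a horospherical path representing a nonzero multiple of the meridian. Since the map is 1-Lipschitz, the open horocusp of boundary length $\ell(K)$ at this puncture maps into the interior of the maximal cusp. Expand these horocusps simultaneously from a small size. A tangency before they reach length $\ell(K)$ would give an essential embedded arc mapping into the cusp, contrary to the claim. Finally, choose very small horocusps at the remaining punctures, of which there are at most two.
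\end{proof}

Now let $F$ be any complete finite-area hyperbolic punctured surface, with horocusps that have disjoint embedded interiors. Write $\ell_v$ for the boundary length of the horocusp at a puncture $v$. For an edge of an ideal triangulation, let $\lambda=\exp(\varrho/2)\ge1$, where $\varrho$ is the distance along the edge between the horocusps.

We use two facts from Penner \cite{Penner}. First, in a triangle whose sides have $\lambda$-lengths $a,b,c$, the horocyclic arc at the corner opposite $a$ has length $a/bc$. Second, there is a \textit{Delaunay} ideal triangulation, with the following properties. The $\lambda$-lengths of each triangle are the side lengths of a Euclidean triangle, and the two Euclidean angles $\theta,\theta'$ opposite each edge satisfy $\cos\theta+\cos\theta'\ge0$.

Fix such a triangulation, and let $d_v$ be the valence of $v$. The area estimate behind the 6-Theorem is $\sum(\ell_v-d_v)\le0$. We show that it survives the introduction of slowly varying weights.

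\begin{lemma}\label{weighted}
Let $f$ be a positive function on the punctures such that $f(u)\le\frac76f(v)$ whenever $u$ and $v$ are joined by an edge. Then
\[
\sum_v f(v)(\ell_v-d_v)\le0.
\]
\end{lemma}

\begin{proof}
Let $\theta_a,\theta_b,\theta_c$ be the Euclidean angles opposite the sides $a,b,c$ of a triangle. Then
\[
\frac{a}{bc}=\frac{\cos\theta_b}{b}+\frac{\cos\theta_c}{c}.
\]
So each edge contributes $(\cos\theta+\cos\theta')/\lambda$ to $\ell_v$ at each of its ends.

Put $\psi(\lambda)=\max(1/\lambda,1/\sqrt2)$, and let $f_a$ be the sum of the values of $f$ at the two ends of the side $a$. By the Delaunay condition, replacing $1/\lambda$ with $\psi(\lambda)$ does not decrease any contribution. It therefore suffices to show, for each triangle, that
\[
f_ay_a+f_by_b+f_cy_c\le0,\qquad\text{where } y_a=\psi(a)\cos\theta_a-\tfrac12
\]
and $y_b,y_c$ are defined in the same way. Assume $a\ge b\ge c\ge1$.

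\medskip
\textbf{Case One:} $a\le\sqrt2$.
\medskip

Here the sum equals $\sum f(v)(k_v-1)$, taken over the three corners, where $k_v$ is the length of the horocyclic arc. Only the arc $k=a/bc\le\sqrt2$ can exceed 1. If it does, the other two arcs have length at most $1/k$. The sum is then at most a positive multiple of
\[
(k-1)-\tfrac{12}{7}\big(1-\tfrac1k\big)=(k-1)\big(1-\tfrac{12}{7k}\big),
\]
which is negative.

\medskip
\textbf{Case Two:} $a>\sqrt2$.
\medskip

Let $Y=y_a+y_b+y_c+\frac32$. If $b\ge\sqrt2$, put $z=\sin(\theta_c/2)$. Then $\cos\theta_a+\cos\theta_b\le2z$, so
\[
Y\le 1-2z^2+\sqrt2\,z\le\tfrac54.
\]
If $b\le\sqrt2$, then
\[
Y=\frac{1}{bc}\Big(a+\frac{b^2+c^2-a^2}{2\sqrt2}\Big)\le\frac{b^2+c^2+2}{2\sqrt2\,bc}\le\sqrt2.
\]
The last step uses $(b-c)^2\le b-c\le bc-1$.

In both situations, $y_a+y_b+y_c\le\sqrt2-\frac32<-\frac1{12}$. We also have $y_a<0$ and $y_b,y_c\le\frac12$, so the positive terms add up to at most 1. The ratio of any two of $f_a,f_b,f_c$ is at most $\frac{13}{12}$. Hence the weighted sum is at most $\min(f_a,f_b,f_c)\big(y_a+y_b+y_c+\frac1{12}\big)$, which is negative.
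\end{proof}

We will concentrate the weights near the vertices whose valence is not 6. The next lemma controls their total.

\begin{lemma}\label{growth}
Let $D$ be a nonempty set of vertices in a triangulated closed connected surface, such that all other vertices have valence 6. Put $d(D)=\sum_{v\in D}d_v$. For $j\ge1$, at most $j\,d(D)$ vertices lie at graph distance $j$ from $D$.
\end{lemma}

\begin{proof}
Call the distance from $D$ the \textit{level}. At a vertex of positive level, each of the six ends of edges points down, points up, or stays level. At least one points down. An end pointing down is never next to an end pointing up. So if $i$ ends point down, then at most $\max(4-i,0)$ point up. Call the vertex \textit{extreme} if $i=1$.

Let $w$ be extreme of level $j+1\ge2$, with its downward edge ending at $v$. The two ends next to this edge at $w$ stay level. So the two ends next to it at $v$ point up. Thus $v$ is extreme, and the edge is the middle one of its three upward edges. It follows that $w$ is determined by $v$. The number of extreme vertices therefore does not increase with the level, and it is at most $d(D)$ at every level.

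Let $n_j$ be the number of edges between levels $j-1$ and $j$. Then $n_1\le d(D)$. Only an extreme vertex can have more upward than downward ends, and the excess is at most 2. So $n_j\le(2j-1)\,d(D)$. Every vertex of level $j$ that is not extreme has at least two downward ends. Hence level $j$ has at most $(n_j+d(D))/2\le j\,d(D)$ vertices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gapthm}]
Let $F$ be the surface given by Lemma \ref{planar}. Shrinking horocusps if necessary, we may assume that all but at most two of them have boundary length $6-\delta=\min(\ell(K),6)$. Call these punctures \textit{ordinary}.

In the Delaunay triangulation, put $\kappa_v=6-d_v$ if $v$ is ordinary, and $\kappa_v=-d_v$ otherwise. Then
\[
\ell_v-d_v\ge\kappa_v-\delta
\]
for every $v$. Since $F$ is a punctured sphere, $\sum(6-d_v)=12$, and hence $\sum\kappa_v\ge0$.

Let $D$ be the set of punctures with $\kappa_v\ne0$, which is nonempty. Let $\kappa_+$ be the sum of the positive $\kappa_v$, and let $\kappa_-$ be the absolute value of the sum of the negative ones. Then $\kappa_+\ge\kappa_-$ and $\kappa_+>0$. We have $d_v\le5\kappa_v$ when $\kappa_v>0$, and $d_v\le7|\kappa_v|$ when $\kappa_v<0$. Therefore $|D|\le2\kappa_+$ and $d(D)\le12\kappa_+$.

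Define $f(v)=1$ if $\kappa_v>0$, $f(v)=6/7$ if $\kappa_v<0$, and $f(v)=(6/7)^j$ if $v$ lies at distance $j\ge1$ from $D$. This function satisfies the hypothesis of Lemma \ref{weighted}, so
\[
\delta\sum_vf(v)\ \ge\ \sum_vf(v)\kappa_v\ =\ \kappa_+-\tfrac67\kappa_-\ \ge\ \tfrac17\kappa_+.
\]
On the other hand, Lemma \ref{growth} gives
\[
\sum_vf(v)\ \le\ 2\kappa_++12\kappa_+\sum_{j\ge1}j\big(\tfrac67\big)^j\ =\ 506\,\kappa_+.
\]
Thus $\delta\ge1/3542$, and so $\ell(K)<6-\frac1{4000}$.
\end{proof}

By geometrization, a closed orientable 3-manifold that is neither reducible nor Seifert fibered is hyperbolic or toroidal. Applying Theorem \ref{gapthm} to the core of a Dehn filling gives our last result.

\begin{cor}
Let a slope on the maximal cusp of an orientable one-cusped hyperbolic 3-manifold have length at least $6-\frac1{4000}$. Then the filled manifold is irreducible and is not Seifert fibered. It is either hyperbolic or contains an essential torus.
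\end{cor}

\end{document}
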